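# Roe algebras and quasi-local algebras have different K-theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a metric space of bounded geometry for which the inclusion of the Roe algebra into the quasi-local algebra is neither injective nor surjective on K-theory. This holds in both degrees, rationally, and for every coefficient Hilbert space. The kernel contains classes in the range of the coarse assembly map. The proof uses graphs with expanding fibers to make a high-dimensional Gaussian de Rham operator quasi-local in bounded degree.

## 1. Introduction

Let $X$ be a discrete metric space of bounded geometry and let $\mathcal H\neq0$ be a separable Hilbert space. An operator $T$ on $\ell^2(X;\mathcal H)$ is *locally compact* if its matrix entries are compact. It is *quasi-local* if
$$\mathrm{ql}_R(T):=\sup\{\|\chi_UT\chi_V\|: d(U,V)>R\}\longrightarrow0\qquad(R\to\infty).$$
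The locally compact quasi-local operators form the *quasi-local algebra* $C_q^*(X;\mathcal H)$. It contains the *Roe algebra* $C^*(X;\mathcal H)$, the closure of the locally compact operators of finite propagation. For $\dim\mathcal H=\infty$ these are the ordinary algebras $C^*(X)\subseteq C^*_q(X)$. For $\mathcal H=\mathbb C$ they are the uniform algebras $C^*_u(X)\subseteq C^*_{uq}(X)$.

Both notions go back to Roe [Roe]. Indices of Dirac operators lie in the K-theory of the Roe algebra, whereas indices of pseudodifferential operators naturally lie in that of the quasi-local algebra [Eng]. This leads to the following question, recorded in [LZZ, Question 1.1].

> Is $\iota_i\colon K_i(C^*(X;\mathcal H))\to K_i(C^*_q(X;\mathcal H))$ an isomorphism?

**Previous results.** Špakula and J. Zhang [SZ], extending [ST], proved that the two algebras coincide if $X$ has property A. Ozawa [Oza] showed that they differ for expanders. Fu, Li and J. Zhang [FLZ] showed that they differ whenever property A fails.

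Li, J. Zhang and Zhu [LZZ] found the first K-theoretic difference: for expanders of logarithmic girth and $\mathcal H=\mathbb C$, the map $\iota_0$ is not surjective. Their proof uses rank bounds specific to the uniform algebra. They leave the ordinary case open, and note that they know no example in which injectivity fails. The ordinary case is again stated as open in [FLZ] (November 2026).

**New results.** We settle both problems. We embed the uniform algebras in the others using a fixed unit vector $e_1\in\mathcal H$.

**Theorem A.** *There are finite connected graphs $X_n$ ($n\ge2$) of degree at most $21$, containing cycles $S_n$ of length $2^n$, with the following properties. Let $X$ be their coarse disjoint union. Let $u_n$ be the permutation unitary that rotates $S_n$ by one step and fixes the rest of $X_n$. For a bounded integer sequence $m=(m_n)$, put $u^m=\bigoplus_n u_n^{m_n}$. Then:*

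*(a) $[u^m]=0$ in $K_1(C^*_{uq}(X))$ for every $m$;*

*(b) $[u^m]\ne0$ in $K_1(C^*(X))$ unless $m$ is finitely supported.*

*Hence $\iota_1$ is not rationally injective for any $\mathcal H$.*

**Theorem B.** *There is a metric space of bounded geometry such that, for every $\mathcal H$ and for $i=0,1$, both the kernel and the cokernel of $\iota_i$ have rational rank $2^{\aleph_0}$.*

The classes $[u^m]$ come from the subspace $\bigsqcup S_n$, which has asymptotic dimension one (Section 6). By [Yu] and naturality, they lie in the range of the coarse assembly map. So a nonzero higher index can vanish in the quasi-local algebra.

Our spaces contain expanders. We do not decide the question for spaces that coarsely embed into Hilbert space.

**Method and credit.** We start from T. Zhang's counterexample to embedding rigidity [Zha]. He places an expander over each vertex of a base graph and joins adjacent fibers by matchings. The fiberwise constant functions then carry the operators of the base.

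We apply this idea to a base of unbounded degree, namely Gaussian space with its noise kernel, using partial matchings. We show that functions of the Bott–Dirac operator of Higson, Kasparov and Trout [HKT] become quasi-local, uniformly in the dimension. The use of high dimensions is inspired by Yu's spheres [Yu, §8].

Fibers that shrink to a point along a cycle also appear in OpenAI's counterexample to the coarse Novikov conjecture [OAI]. There the index vanishes already in the Roe algebra. Our passage to scalar coefficients is a variant of Ozawa's embedding of matrix algebras [Oza].

Part (b) combines lifting to covers, as in [WY], with a determinant argument in the style of Exel and Loring [EL] and the Koszul relation in the K-theory of lens spaces. It exploits the difference between scalar and operator-valued slowly varying functions studied in [BCZ, FLZ].

## 2. Tools

Graphs carry the path metric, which is infinite between components. Loops and repeated edges are discarded, and products of graphs are Cartesian.

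### 2.1. Expanders and polynomials

There are $\gamma>0$ and, for each $c\ge0$, a connected graph $F_c$ on $\mathbb Z/2^c$ of degree at most $4$ whose Laplacian $\Delta$ has spectrum in $\{0\}\cup[\gamma,8]$. (Use [Fri] for large $c$ and paths for small $c$.) Let $q_c$ be the projection onto the constant functions. Then
$$\|q_c-(1-\Delta/8)^k\|\le(1-\gamma/8)^k,\tag{1}$$
so the $q_c$ are quasi-local, uniformly in $c$. If $h\colon F_c\to\mathbb R$ is $L$-Lipschitz with mean $\bar h$, the spectral gap gives
$$\operatorname{avg}_{F_c}|h-\bar h|^2\le C_0L^2,\qquad C_0=2/\gamma.\tag{2}$$

We also use hypercontractivity [OD, Chapters 9 and 11]. A polynomial $f$ of degree at most $k$ in independent standard Gaussians, or in independent uniform signs, satisfies
$$\|f\|_4^2\le3^k\|f\|_2^2.\tag{3}$$
This extends to vector-valued $f$, because $\|\sum_i|f_i|^2\|_2\le\sum_i\|f_i\|_4^2$.

### 2.2. Quasi-local K-classes

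Let $Z=(Z_n)$ be a sequence of finite graphs, with a finite group $G_n$ acting on $Z_n$. A *module* over $Z_n$ is a separable Hilbert space $E=\bigoplus_{z\in Z_n}E_z$ with a unitary $G_n$-action such that $gE_z=E_{gz}$. A bounded sequence $(T_n)$ of operators on modules is *quasi-local* if
$$\lim_{R\to\infty}\limsup_{n\to\infty}\mathrm{ql}_R(T_n)=0.$$
Such sequences are closed under sums, products, adjoints and uniform limits. If the $Z_n$ are connected, one may replace $\limsup_n$ by $\sup_n$.

Let $Q(Z)$ be the C\*-algebra of quasi-local sequences of invariant compact operators on the modules $\ell^2(Z_n)\otimes\ell^2(G_n)\otimes\ell^2(\mathbb N)$. Put $Q_i(Z)=K_i(Q(Z))$.

Every module embeds in this standard one equivariantly and with propagation zero. To see this, map $f$ to $\sum_z\delta_z\otimes\chi_zf\in\ell^2(Z_n)\otimes E$, and embed the representation $E$ in a multiple of the regular one. Hence a quasi-local sequence of invariant projections or unitaries on finite-dimensional modules has a class in $Q_0(Z)$ or $Q_1(Z)$.

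Invariant partial isometries of uniformly bounded propagation are multipliers of $Q(Z)$. So the class does not depend on the embedding, and it is unchanged by transport along equivariant isometries of uniformly bounded propagation.

We use three operations.

* **Inclusions** of invariant subgraphs induce maps on $Q_i$.
* **Products.** On $Z\times Z'$, with the diagonal action, $\mathrm{ql}_R(T\otimes1)\le\mathrm{ql}_R(T)$, because $T\otimes 1$ preserves each slice $Z\times\{z'\}$. Tensor products therefore give a bilinear map $Q_1(Z)\times Q_0(Z')\to Q_1(Z\times Z')$. It is natural for inclusions, and $[u]\times[e]=[1+(u-1)\otimes e]$.
* **Descent.** For free actions, restriction to invariant vectors gives a map $Q_i(Z)\to Q_i(Z/G)$, where $Z/G$ carries the trivial group. Quasi-locality is preserved because $R$-separated sets have $R$-separated preimages.

From now on we usually suppress the index $n$.

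### 2.3. Telescopes

Let $Z^k\to Z^{k-1}\to\dots\to Z^0$ be equivariant maps between the vertex sets of graphs, each at most two-to-one. The length $k$ may depend on $n$. The *telescope* is the disjoint union of these graphs, with an extra edge from each vertex to its image. This raises degrees by at most $3$.

Suppose that each level $Z^j$ carries a finite-dimensional module with an invariant projection $x_j$, and that $\bigoplus_jx_j$ is quasi-local. In the K-theory of the telescope,
$$\Big[\bigoplus_{j\ge1}x_j\Big]=\Big[\bigoplus_{j\ge1}x_{j-1}\Big]\quad\Longrightarrow\quad[x_k]=[x_0].\tag{4}$$
This follows by subtracting both sides from $[\bigoplus_{j\ge0}x_j]$. The same holds for unitaries. The hypothesis of (4) holds whenever equivariant isometries of propagation one transport each $x_{j-1}$ to $x_j$.

## 3. Gaussian space with expanding fibers

Fix $n\ge2$. Put $p=2^n$, $\ell=2n$ and $\omega=e^{2\pi i/p}$, and let $G=\langle\omega\rangle\subset\mathbb C$.

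### 3.1. The operator

Let $\mu$ be the standard Gaussian measure on $\mathbb C^N=\mathbb R^{2N}$, where $N$ is chosen below. Let $\mathcal F$ be the space of complex differential forms with coefficients in $L^2(\mu)$, and let $\Gamma$ be its grading by parity. Write $\epsilon_i$ for exterior multiplication by $dx_i$, and put
$$D=d+d^*=\sum_{i=1}^{2N}\big(\epsilon_i\partial_i+\epsilon_i^*(x_i-\partial_i)\big).$$
For a Hermite polynomial $H_\alpha$, the commutation relations give
$$D^2(H_\alpha\,dx_I)=(|\alpha|+|I|)\,H_\alpha\,dx_I.$$
So $D$ is essentially self-adjoint on polynomial forms. Its kernel consists of the constant functions, and its other eigenvalues have modulus at least $1$. It anticommutes with $\Gamma$ and commutes with the action of $G$ induced by scalar multiplication on $\mathbb C^N$.

For $1\le j\le\ell$, let $\mathcal F_j$ be the spectral subspace of $D$ for $[-2^j,2^j]$, with projection $\Pi_j$. It is finite-dimensional. Each $f\in\mathcal F_j$ is a vector-valued polynomial of degree at most $4^j$, so
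$$\|\nabla f\|_2\le2^j\|f\|_2.\tag{5}$$

Let $\mathbb P_j$ be the law of the pair $(x,z)$ given by
$$z=\rho x+\sigma y,\qquad\sigma=2^{-j},\quad\rho=\sqrt{1-\sigma^2},$$
where $x,y$ are independent with law $\mu$. This law is symmetric and $G$-invariant. It has marginals $\mu$ and a positive density.

### 3.2. Discretization

Put $\tau=n^{-2}9^{-4^\ell}$. Under $\mathbb P_\ell$, the law of large numbers gives
$$\Big|\frac x{|x|}-\frac z{|z|}\Big|^2\longrightarrow2(1-\rho)\le2p^{-4}$$
in probability as $N\to\infty$. Fix $N$ so that $\big|x/|x|-z/|z|\big|\ge\frac32p^{-2}$ has probability less than $\tau$.

Consider the sector where the first complex coordinate has argument in $[0,2\pi/p)$. Up to null sets it is a fundamental domain for $G$, and as a measure space it is isomorphic to an interval. Take its dyadic partitions and their translates by $G$. For each $b\ge n$ this gives a partition of $\mathbb C^N$ into cells $B_a$ of equal measure. We index them by $a\in A=\mathbb Z/2^b$ so that $\omega$ acts by $a\mapsto a+2^b/p$.

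Write $a(x)$ for the index of the cell containing $x$. Let $\xi_a$ be the mean of $x/|x|$ on $B_a$, normalized to length one. The mean is nonzero because the cell lies in a sector. We have $\xi_{ga}=g\xi_a$.

As $b\to\infty$, averaging over cells converges strongly to the identity on $L^1(\mu)$, and hence uniformly on compact subsets. We can therefore fix $b$ with the following two properties.

* **(P1)** Call a pair $(a,a')$ *long* if $|\xi_a-\xi_{a'}|>2p^{-2}$. Then $\mathbb P_\ell\big((a(x),a(z))\text{ is long}\big)\le\tau$.
* **(P2)** For every $j\le\ell$ and every unit vector $f\in\mathcal F_j$, both $|f|^2$ and $w_f(z):=\mathbb E_j(|f(x)|^2\mid z)$ lie within $1/n$ of their cell averages in $L^1(\mu)$.

### 3.3. The graphs

The matrices $P_j(a,a')=2^b\,\mathbb P_j(B_a\times B_{a'})$ are doubly stochastic and $G$-invariant, with positive entries. Choose $c\ge b$ so that all these entries are at least $2^{-c}$. Put $F=F_c$ and $q=q_c$.

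For each $j$, choose subsets $O(a,a'),I(a,a')\subseteq F$ of size
$$\lfloor|F|P_j(a,a')\rfloor\ \ge\ \tfrac12|F|P_j(a,a'),\tag{6}$$
together with a bijection between them. We require that the sets $O(a,a')$ be disjoint for fixed $a$, and that the sets $I(a,a')$ be disjoint for fixed $a'$. This is possible because $P_j$ is doubly stochastic. Since $G$ acts freely on $A$, we can make all choices depend only on the $G$-orbit of $(a,a')$.

Define a graph $\Sigma_j$ on $A\times F$ as follows. Each fiber $\{a\}\times F$ carries the edges of $F$. For each pair $(a,a')$, match $\{a\}\times O(a,a')$ with $\{a'\}\times I(a,a')$ by the chosen bijection. **When $j=\ell$, omit the matchings for long pairs.** Each $\Sigma_j$ is a $G$-graph of degree at most $6$.

Put $\mathcal V=\bigoplus_a1_{B_a}\mathcal F_\ell$, so that $\mathcal F_\ell\subseteq\mathcal V\subseteq\mathcal F$. We regard $\mathcal V\otimes\ell^2(F)$ as a finite-dimensional module over $A\times F$, with $1_{B_a}\mathcal F_\ell\otimes\delta_i$ placed at $(a,i)$. The subspace $\mathcal V$ reduces $\Gamma$ and every function of $D$ supported in $[-2^\ell,2^\ell]$.

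The following estimate is the core of the construction.

**Proposition 1.** *Let $\phi\in C^\infty(\mathbb R)$ vanish outside $[-1,1]$. Regard $T_j=\phi(2^{-j}D)\otimes q$ as an operator over $\Sigma_j$. Then*
$$\lim_{R\to\infty}\limsup_{n\to\infty}\max_{1\le j\le\ell}\mathrm{ql}_R(T_j)=0.$$

*Proof.* Suppose $d(U,V)>R$. Put $L=1/R$ and $h=\min\{1,L\,d(\cdot,V)\}$. Then $\chi_UT_j\chi_V=\chi_U[h,T_j]\chi_V$.

Let $\bar h(a)$ be the mean of $h$ on the fiber over $a$. We also view $\bar h$ as a step function on $\mathbb C^N$. By (2), $\|(h-\bar h)(1\otimes q)\|\le\sqrt{C_0}L$. Hence
$$\|[h,T_j]\|\le2\sqrt{C_0}L\|\phi\|_\infty+\|[\bar h,\phi(2^{-j}D)]\|.\tag{7}$$
It remains to estimate the last commutator on $\mathcal F$.

*Step 1: rows and columns.* Define
$$\alpha(a,a')=\min\Big\{1,\ 3L^2+3\operatorname*{avg}_{i\in O(a,a')}|h(a,i)-\bar h(a)|^2\Big\},$$
$$\beta(a,a')=\min\Big\{1,\ 3\operatorname*{avg}_{i\in I(a,a')}|h(a',i)-\bar h(a')|^2\Big\}.$$
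Averaging the triangle inequality over the edges of a matching, and using $0\le\bar h\le1$, gives
$$|\bar h(a)-\bar h(a')|^2\le\alpha(a,a')+\beta(a,a')+1_{\rm omitted}(a,a').\tag{8}$$
Put $\delta=(3+6C_0)L^2$. By (2), (6) and disjointness,
$$\sum_{a'}P_j(a,a')\alpha(a,a')\le\delta,\qquad\sum_aP_j(a,a')\beta(a,a')\le\delta.\tag{9}$$

*Step 2: a weighted estimate.* Put
$$v(x)=\mathbb E_j\big(|\bar h(z)-\bar h(x)|^2\mid x\big),\qquad\theta=\|v^{1/2}\Pi_j\|.$$
We claim that, for every integer $k\ge1$,
$$\theta^2\le\delta+\frac2n+\frac2k+2\cdot3^k\Big(\sqrt\delta+\frac1n\Big).\tag{10}$$
Let $f\in\mathcal F_j$ be a unit vector. We evaluate (8) at $(a(x),a(z))$ and integrate its three terms against $|f(x)|^2$.

By Cauchy–Schwarz, (P1) and (3), the omitted pairs contribute at most $\tau^{1/2}3^{4^\ell}=1/n$. By (P2) and (9), the term $\alpha$ contributes at most $\delta+1/n$.

For the term $\beta$, use symmetry to write $x=\rho z+\sigma y'$, with $y'$ standard Gaussian and independent of $z$. Split $f(\rho z+\sigma y')=f_{\le k}+f_{>k}$ according to Hermite degree in $y'$. By (5),
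$$\mathbb E|f_{>k}|^2\le\frac1k\,\mathbb E\big|\nabla_{y'}[f(\rho z+\sigma y')]\big|^2=\frac{\sigma^2}k\|\nabla f\|_2^2\le\frac1k.$$
Now condition on $z$. Cauchy–Schwarz, $\beta^2\le\beta$ and (3) give
$$\mathbb E(\beta|f_{\le k}|^2\mid z)\le3^k\,\mathbb E(\beta\mid z)^{1/2}\,w_f(z).$$
By (9) and Jensen's inequality, $\mathbb E(\beta\mid z)^{1/2}$ has average at most $\sqrt\delta$ on every cell. It is also bounded by $1$. Since $\int w_f\,d\mu=1$, (P2) yields
$$\mathbb E(\beta|f_{\le k}|^2)\le3^k(\sqrt\delta+1/n).$$
Together with $|f|^2\le2|f_{\le k}|^2+2|f_{>k}|^2$, this proves (10).

*Step 3: smoothing.* Put $h'(x)=\mathbb E_j(\bar h(z)\mid x)$. This function is real, smooth and bounded. Differentiating the Gaussian kernel in a unit direction $e$ gives
$$\partial_eh'(x)=\frac\rho\sigma\,\mathbb E_j\big(\langle y,e\rangle(\bar h(z)-\bar h(x))\mid x\big).$$
Thus $|\nabla h'|\le2^jv^{1/2}$. Jensen's inequality also gives $|h'-\bar h|\le v^{1/2}$.

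Put $D'=2^{-j}D$. Multiplication by $h'$ preserves the domain of $D$, and $[D,h']=\sum_i(\partial_ih')(\epsilon_i-\epsilon_i^*)$. So $|[D,h']f|=|\nabla h'|\,|f|$ pointwise. Consequently
$$\|[D',h']\Pi_j\|\le\theta,\qquad\|(h'-\bar h)\Pi_j\|\le\theta.$$
Since $\Pi_j$ commutes with $D'$, Duhamel's formula gives $\|[e^{itD'},h']\Pi_j\|\le|t|\theta$.

Write $\phi(s)=\int\hat\phi(t)e^{its}dt$ and $C_\phi=\int|t\hat\phi(t)|\,dt$. Then $\|[\phi(D'),h']\Pi_j\|\le C_\phi\theta$. Applying this to $\bar\phi$ and taking adjoints gives $\|\Pi_j[\phi(D'),h']\|\le C_\phi\theta$. Since $\phi(D')=\Pi_j\phi(D')\Pi_j$, the compression of this commutator by $1-\Pi_j$ is zero. Hence
$$\|[\phi(D'),\bar h]\|\le2(C_\phi+\|\phi\|_\infty)\theta.$$
Combine this with (7) and (10), and let $n\to\infty$, then $R\to\infty$, then $k\to\infty$. ∎

### 3.4. A class that behaves like a fixed point

For $0\le b'\le\min(b,c')$, define a graph $\Omega_{b',c'}$ on $\mathbb Z/2^{b'}\times F_{c'}$. It has the edges of $F_{c'}$ in each fiber, and the edges $(a,i)\sim(a+i,i)$. Let $\omega$ act by adding $2^b/p$ to the first coordinate.

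Let $s$ be the permutation unitary $(a,i)\mapsto(a+i,i)$. Since $i$ is equidistributed modulo $2^{b'}$, the projection onto the constants in $\ell^2(\Omega_{b',c'})$ equals $(1\otimes q_{c'})s(1\otimes q_{c'})$. By (1), these projections are uniformly quasi-local.

Put $\Sigma=\Sigma_\ell$ and $\Sigma_0=\Omega_{b,c}$. Let $\widehat\Sigma$ be the telescope of
$$\Sigma_\ell\to\dots\to\Sigma_0=\Omega_{b,c}\to\Omega_{b-1,c}\to\dots\to\Omega_{0,c}\to\Omega_{0,c-1}\to\dots\to\Omega_{0,0}=\{o\}.$$
The first $\ell$ maps are the identity on $A\times F$, and the others are reductions. The graph $\widehat\Sigma$ is connected, has degree at most $9$, and has the $G$-fixed vertex $o$. Let $[o]$ be the class of the trivial one-dimensional module at $o$.

**Proposition 2.** *There is $\kappa\in Q_0(\Sigma)$ whose image in $Q_0(\widehat\Sigma)$ is $[o]$.*

*Proof.* Choose a smooth odd real function $\chi$ equal to $1$ on $[1,\infty)$, and put $\psi=-e^{i\pi\chi}$. Then $\psi(0)=-1$, $\psi=1$ outside $(-1,1)$, and $\psi(-t)=\overline{\psi(t)}$. Since $\Gamma$ anticommutes with $D$, each $\Gamma\psi(tD)$ is a self-adjoint unitary. For $t\ge2^{-\ell}$ we obtain invariant projections on $\mathcal V\otimes\ell^2(F)$:
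$$e^+=\tfrac12(1+\Gamma)\otimes q,\qquad e(t)=\tfrac12\big(1+\Gamma\psi(tD)\big)\otimes q.$$
A subscript $j$ will mean that a projection is placed on $\Sigma_j$.

By (1) and Proposition 1, $\bigoplus_{j=1}^\ell e(t2^{-j})_j$ is quasi-local for each $t\in[1,2]$. In particular, we may define
$$\kappa=[e^+_\ell]-[e(2^{-\ell})_\ell]\in Q_0(\Sigma).$$
The direct sum depends norm-continuously on $t$, uniformly in $n$. At $t=2$, moving each summand down one level gives $\bigoplus_{j=0}^{\ell-1}e(2^{-j})_j$. So (4) applies to the projections $e(2^{-j})_j$. It also applies to the $e_j^+$. In $Q_0(\widehat\Sigma)$ we obtain
$$\kappa=[e_0^+]-[e(1)_0].$$

Let $\Pi_{\ker}$ be the projection onto $\ker D$. Then $\psi(D)=1-2\Pi_{\ker}$, so $e^+-e(1)=\Pi_{\ker}\otimes q$. The equivariant isometry $\delta_a\mapsto2^{b/2}1_{B_a}$ has propagation zero, and it identifies $\Pi_{\ker}\otimes q$ with the projection onto the constants in $\ell^2(\Omega_{b,c})$.

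Each remaining map in the telescope is exactly two-to-one. Pullback divided by $\sqrt2$ is therefore an equivariant isometry of propagation one that preserves constant unit vectors. Another application of (4) gives $\kappa=[o]$. ∎

## 4. The space, and the proof of Theorem A(a)

### 4.1. A join

Let $C$ be the cycle on $\mathbb Z/p^2$, with $\omega$ acting by $t\mapsto t+p$. Let $\tilde u$ be rotation by one step on $\ell^2(C)$.

Take copies $C^{(0)},\dots,C^{(p^2)}$ of $C$, and let $\widehat C$ be the telescope of
$$C=C^{(0)}\to\dots\to C^{(p^2)}\to\mathbb Z/(p^2/2)\to\mathbb Z/(p^2/4)\to\dots\to\{0\}.$$
The maps are identities followed by reductions. Every level has the edges $t\sim t+1$, and $\omega$ acts on it by adding $p$. The degree of $\widehat C$ is at most $5$.

Place the module $\ell^2(C)$ on every level, with $\delta_t$ at the image of $t$. On each level $\tilde u$ has propagation at most one. On the last level it has an invariant logarithm of norm at most $\pi$ and propagation zero. By (4),
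$$[\tilde u]=0\quad\text{in }Q_1(\widehat C).\tag{11}$$

Now define
$$J=(\widehat C\times\Sigma)\cup(C\times\widehat\Sigma)\subseteq\widehat C\times\widehat\Sigma.$$
This is a connected $G$-graph of degree at most $14$.

**Lemma 3.** *There is a map $\xi$ from $J$ to the unit sphere of $\mathbb C^{N+1}$ that is $2\pi p^{-2}$-Lipschitz and satisfies $\xi(gy)=g\xi(y)$. In particular, $G$ acts freely on $J$.*

*Proof.* Put $\zeta(t)=e^{2\pi it/p^2}$ and $\vartheta_r=\pi r/(2p^2)$. On $C\times\widehat\Sigma$, set $\xi(t,\cdot)=(\zeta(t),0)$. On $C^{(r)}\times\Sigma$, set
$$\xi(t,(a,i))=(\cos\vartheta_r\,\zeta(t),\ \sin\vartheta_r\,\xi_a).$$
On the rest of $\widehat C\times\Sigma$, set $\xi(t,(a,i))=(0,\xi_a)$. These formulas are equivariant and agree on $C\times\Sigma$.

Along a cycle edge, $\xi$ changes by at most $2\pi p^{-2}$. Between levels of $\widehat C$, it changes by at most $\frac\pi2p^{-2}$. Along an edge of $\Sigma$, it changes by at most $2p^{-2}$, because long pairs were omitted. Along all other edges it is constant. ∎

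Let $Y=J/G$. It contains the cycle $(C\times\{o\})/G$ of length $p$. Let $u$ be the rotation of this cycle, extended by the identity.

In $Q_1(J)$ we have
$$[\tilde u]\times[o]=[\tilde u]\times\kappa=0.$$
The first equality holds in $C\times\widehat\Sigma$, by Proposition 2. The second holds in $\widehat C\times\Sigma$, by (11). Descent gives
$$[u]=0\quad\text{in }Q_1(Y).\tag{12}$$
This is already the required vanishing for the ordinary quasi-local algebra. One more expanding fiber gives it for the uniform algebra.

### 4.2. Removing the coefficients

Matrices over $Q(Y)$ can be absorbed in the coefficient space. So (12) gives a path of unitaries $v_t\in1+Q(Y)$ from $1$ to $u$, where $u$ acts on $\ell^2(Y_n)\otimes e_1$.

For each $n$, the operators $v_{t,n}-1$ form a compact set of compact operators. Choose a coefficient subspace $\mathbb C^{s+1}\ni e_1$, with $s=s_n$, such that their compressions $x_{t,n}$ to $\ell^2(Y_n)\otimes\mathbb C^{s+1}$ approximate them within $1/2$. Then $x_t$ is a continuous path of quasi-local sequences, and $\|(1+x_t)^{-1}\|\le2$.

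Identify the set $F_s$ with $\{\pm1\}^s$. Let $\Theta\colon\mathbb C^{s+1}\to\ell^2(F_s)$ be an isometry onto the affine functions that sends $e_1$ to the constant unit vector. We also write $\Theta$ for $1\otimes\Theta$. We claim that $\Theta x_t\Theta^*$ is quasi-local on $Y\times F_s$.

Given $U,V$ with $d(U,V)>R$, take $h$ as in the proof of Proposition 1. Its fiberwise mean $\bar h$ is $1/R$-Lipschitz on $Y$. On each fiber apply Cauchy–Schwarz, (2) and (3), using $|h-\bar h|\le1$. This gives
$$\|(h-\bar h)\Theta\|\le\varepsilon_R:=\big(3\sqrt{C_0}/R\big)^{1/2}.$$
The sets $U'=\{\bar h\ge2/3\}$ and $V'=\{\bar h\le1/3\}$ are at distance at least $R/3$. We have $|h-\bar h|\ge1/3$ at the points of $U$ not lying over $U'$, and likewise for $V$. Therefore
$$\|\chi_U\Theta x_t\Theta^*\chi_V\|\le\|\chi_{U'}x_t\chi_{V'}\|+6\varepsilon_R\|x_t\|,$$
which proves the claim.

Let $\widehat F$ be the telescope of the reductions $F_s\to\dots\to F_0=\{o'\}$. Define
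$$X_n=Y_n\times\widehat F,\qquad S_n=\big((C\times\{o\})/G\big)\times\{o'\}.$$
The graph $X_n$ is connected, of degree at most $14+7=21$.

Write $Q_u(Z)$ for the algebra of quasi-local sequences on the spaces $\ell^2(Z_n)$. The path of invertibles $1+\Theta x_t\Theta^*$ shows that $[u]\times[q_s]=0$ in $K_1(Q_u(X))$. The last paragraph of the proof of Proposition 2, applied to $\widehat F$, uses only partial isometries on $\ell^2(\widehat F)$. It therefore gives $[q_s]=[o']$ in $K_0(Q_u(\widehat F))$. Hence
$$[(u_n)]=[u]\times[o']=0\quad\text{in }K_1(Q_u(X)).$$

Every set of indices $n$ defines a central projection of $Q_u(X)$. Cutting down by these projections gives $[u^m]=0$ for all $\{0,1\}$-valued $m$. Such sequences generate the group of bounded integer sequences. Since $Q_u(X)\subseteq C^*_{uq}(X)$, this proves Theorem A(a). ∎

## 5. Proof of Theorem A(b)

Put $\widetilde X_n=J\times\widehat F$, so that $X_n=\widetilde X_n/G$. Extend the map $\xi$ of Lemma 3 to $\widetilde X_n$, constantly along $\widehat F$. Put $K=N+1\ge2$ and $\eta=2\pi p^{-2}$.

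Suppose that $[u^m]=0$ in $K_1(C^*(X))$. We show that $m_n=0$ for all large $n$.

**Step 1: a path of matrices.** After absorbing matrices into $\mathcal H$, there is a path of unitaries in $1+C^*(X)$ from $1$ to $u^m$. Approximate it by a piecewise linear path with the same endpoints, whose vertices lie in $1+C^*(X)$ and have propagation at most some $R\ge\sup_n|m_n|$.

For large $n$ this path preserves $\ell^2(X_n;\mathcal H)$. On that space its finitely many vertices are compact perturbations of $1$. Compress to a sufficiently large finite-dimensional coefficient space $\mathcal H'\ni e_1$. We obtain a continuous path $T_t$ on $\ell^2(X_n;\mathcal H')$ with
$$T_0=1,\qquad T_1=u_n^{m_n}\oplus1,\qquad\operatorname{prop}T_t\le R,\qquad\|T_t^*T_t-1\|\le\tfrac14.$$
The number $R$ does not depend on $n$.

**Step 2: lifting.** For $g\ne1$ we have $d(y,gy)\ge|1-g|/\eta\ge2p/\pi$. Take $n$ so large that this exceeds $8R$. An operator $T$ on $\ell^2(X_n;\mathcal H')$ of propagation at most $2R$ then has an invariant lift $\widetilde T$, defined by
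$$\widetilde T_{xy}=T_{Gx,Gy}\ \text{ if }d(x,y)\le2R,\qquad\widetilde T_{xy}=0\ \text{ otherwise}.$$
Lifting is linear, unital and $*$-preserving. It is multiplicative on pairs of operators of propagation at most $R$.

Let $\nu$ bound the size of $2R$-balls in all the $\widetilde X_n$. For any $L$-Lipschitz operator-valued function $\Phi$ on $\widetilde X_n$, the Schur test gives
$$\|\Phi(\widetilde T\otimes1)-(\widetilde T\otimes1)\Phi\|\le2R\nu L\|T\|.\tag{13}$$

The space $\ell^2(\widetilde X_n;\mathcal H')$ is the orthogonal sum of the $\widetilde T$-invariant subspaces
$$E_j=\{f:f(gy)=g^jf(y)\text{ for all }g,y\},\qquad j\in\mathbb Z/p.$$
The restriction $\widetilde T|_{E_0}$ is unitarily equivalent to $T$. For $0\le j<p$, the function $\Phi=\bar\xi^{\otimes j}$ is $p\eta$-Lipschitz and maps $E_j$ isometrically into $E_0\otimes(\mathbb C^K)^{\otimes j}$. Since $p\eta\to0$, (13) gives $\|\widetilde T\|\le2\|T\|$ for large $n$.

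Applying this to $T_t^*T_t-1$ gives $\|\widetilde T_t^*\widetilde T_t-1\|\le1/2$. So $\widetilde T_t$ is invertible, with inverse of norm at most $\sqrt2$. Let $\lambda_j\in\mathbb C$ be the value at $t=1$ of the continuous logarithm of $\det(\widetilde T_t|_{E_j})$ that vanishes at $t=0$.

**Step 3: the numbers $\lambda_j$ are all equal.** Let $\Lambda=\Lambda^+\oplus\Lambda^-$ be the exterior algebra of $\mathbb C^K$, graded by parity. Let $g\in G$ act on $\Lambda^l$ by $g^l$, and denote this action by $\Lambda(g)$.

Put $\mathrm{cl}(v)=(v\wedge\cdot)+(v\wedge\cdot)^*$. This operator is self-adjoint and real-linear in $v$, and
$$\mathrm{cl}(v)^2=|v|^2,\qquad\mathrm{cl}(gv)=\Lambda(g)\,\mathrm{cl}(v)\,\Lambda(g)^{-1}.$$
Fix $r\in\mathbb Z/p$ and put
$$E^+=\bigoplus_{l\text{ even}}E_{r+l}\otimes\Lambda^l,\qquad E^-=\bigoplus_{l\text{ odd}}E_{r+l}\otimes\Lambda^l.$$
These are the spaces of $\mathcal H'\otimes\Lambda^\pm$-valued functions with $f(gy)=g^r\Lambda(g)f(y)$. Hence multiplication by $\Phi(y)=\mathrm{cl}(\xi(y))$ is a unitary $E^+\to E^-$.

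Let $T_t^\pm$ be the restriction of $\widetilde T_t\otimes1$ to $E^\pm$, and set
$$w_t=\Phi^*T_t^-\Phi\,(T_t^+)^{-1}.$$
The function $\Phi$ is $\eta$-Lipschitz. By (13), for large $n$ we have $\|w_t-1\|<1$ for all $t$ and $r$. So $\operatorname{Tr}\log w_t$, with the principal logarithm, is a continuous logarithm of $\det T_t^-/\det T_t^+$ that vanishes at $t=0$. Thus
$$\operatorname{Tr}\log w_1=-\sum_{l=0}^K(-1)^l\binom Kl\lambda_{r+l}.\tag{14}$$

We now compute the left side directly. The operator $w_1$ is a multiplication operator. On the $e_1$-component over a point $y$ of the lifted cycle $C$, it equals $\mathrm{cl}(v)\mathrm{cl}(v')|_{\Lambda^+}$, where $v=\xi(y)$ and $v'=\xi(y-m_n)$. Elsewhere it is the identity.

Since $K\ge2$, there is a unit vector $v''$ that is real-orthogonal to $v$ and $v'$. Then $\mathrm{cl}(v'')$ anticommutes with $\mathrm{cl}(v)$ and $\mathrm{cl}(v')$. So the even unitary $\mathrm{cl}(v)\mathrm{cl}(v'')$ conjugates $\mathrm{cl}(v)\mathrm{cl}(v')$ to its inverse $\mathrm{cl}(v')\mathrm{cl}(v)$. The logarithm of $\mathrm{cl}(v)\mathrm{cl}(v')$ therefore has trace zero on $\Lambda^+$. Summing over orbit representatives gives $\operatorname{Tr}\log w_1=0$.

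Let $\mathsf s$ be the cyclic shift on $\mathbb C^{\mathbb Z/p}$. Equation (14), for all $r$, now says that $(1-\mathsf s)^K\lambda=0$. Since $\mathsf s$ is diagonalizable, $(1-\mathsf s)\lambda=0$.

**Step 4: holonomy.** In particular, $\det(\widetilde T_1|_{E_1})=\det(\widetilde T_1|_{E_0})$. On functions on $C$ with $f(t+p)=\omega^jf(t)$, rotation by one step has determinant $(-1)^{p-1}\omega^{-j}$. Hence $\omega^{m_n}=1$, so $2^n$ divides $m_n$. Since $m$ is bounded, $m_n=0$ for large $n$. ∎

## 6. Proof of Theorem B

Fix $\mathcal H$, and let $\mathfrak A(Z)$ denote either $C^*(Z;\mathcal H)$ or $C_q^*(Z;\mathcal H)$. All maps below commute with $\iota$.

Let $\mathcal M$ be the group of bounded integer sequences modulo the finitely supported ones. It is torsion-free of rank $2^{\aleph_0}$. By Theorem A, $m\mapsto[u^m]$ embeds $\mathcal M$ in $\ker\iota_1$ for the space $X$.

**Mayer–Vietoris.** The argument of Higson, Roe and Yu [HRY] applies to both algebras, as follows. For $U\subseteq Z$, write $N_r(U)$ for the $r$-neighborhood of $U$, and let $I_U$ be the closure of $\bigcup_r\mathfrak A(N_r(U))$. By quasi-locality, $I_U$ is an ideal of $\mathfrak A(Z)$, and it consists of the $T$ with $\|T-\chi_{N_r(U)}T\|\to0$.

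By bounded geometry, $N_r(U)$ is a finite union of sets that inject into $U$ with bounded displacement. So $\mathfrak A(U)$ is a full corner in $\mathfrak A(N_r(U))$, and $K_*(I_U)=K_*(\mathfrak A(U))$.

Suppose that $Z=U\cup V$ is *excisive*, meaning that each $N_r(U)\cap N_r(V)$ lies in some $N_{r'}(U\cap V)$. Then $I_U+I_V=\mathfrak A(Z)$ and $I_U\cap I_V=I_{U\cap V}$. This gives the Mayer–Vietoris sequence.

**A cokernel in degree zero.** Let $S=\bigsqcup S_n\subseteq X$. The subgraph $\big((C\times\widehat\Sigma)/G\big)\times\widehat F$ contains the $n$-neighborhood of $S_n$, and it retracts onto the cycle $S_n$ by a $1$-Lipschitz map. So $S$ is coarsely equivalent to a coarse disjoint union of cycles. It therefore has asymptotic dimension one, and hence property A. By [SZ], its two algebras coincide.

Consider the excisive union
$$W=(X\times\{0\})\cup(S\times\mathbb N)\subseteq X\times\mathbb Z,\qquad\mathbb N=\{0,1,\dots\}.$$
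The inclusion $\mathfrak A(S)\to\mathfrak A(S\times\mathbb N)$ is zero on K-theory. Indeed, it factors through $a\mapsto a\otimes e_{00}\in\mathfrak A(S)\otimes\mathcal T$, where $\mathcal T$ is the Toeplitz algebra, and $[e_{00}]=0$ in $K_0(\mathcal T)$.

Hence the Mayer–Vietoris boundary maps $K_0(\mathfrak A(W))$ onto
$$\ker\big(K_1(\mathfrak A(S))\to K_1(\mathfrak A(X))\big).$$
Call this kernel $\mathcal N$ for the Roe algebra and $\mathcal N_q$ for the quasi-local algebra. Then $\operatorname{coker}\iota_0$ for $W$ maps onto $\mathcal N_q/\mathcal N$. By Theorem A, this quotient contains $\mathcal M$.

**Changing degree.** For any $Z$, product with the bilateral shift gives a map
$$K_i(\mathfrak A(Z))\to K_{i+1}(\mathfrak A(Z\times\mathbb Z)).$$
By quasi-locality, compression to the half-space is a homomorphism $\mathfrak A(Z\times\mathbb Z)\to\mathfrak A(Z\times\mathbb N)/I_{Z\times\{0\}}$. Following it by the boundary map gives a map in the opposite direction.

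On the subalgebra $\mathfrak A(Z)\otimes C^*(\mathbb Z)$, this second map is the boundary map of the Toeplitz extension. So the composite is $\pm1$ on $K_i(\mathfrak A(Z))$, by Bott periodicity. The kernel and cokernel of $\iota_i$ for $Z$ are therefore direct summands of the kernel and cokernel of $\iota_{i+1}$ for $Z\times\mathbb Z$.

**A single space.** Each of the following groups has rank at least $2^{\aleph_0}$.

| Space | $X$ | $X\times\mathbb Z$ | $W$ | $W\times\mathbb Z$ |
|---|---|---|---|---|
| Group | $\ker\iota_1$ | $\ker\iota_0$ | $\operatorname{coker}\iota_0$ | $\operatorname{coker}\iota_1$ |

Let $Z$ be the metric wedge of these four spaces at chosen base points. It has bounded geometry and does not depend on $\mathcal H$.

A wedge is an excisive union whose intersection is a point. By Mayer–Vietoris, the map from the direct sum of the four K-groups to $K_i(\mathfrak A(Z))$ has finitely generated kernel and cokernel. So for $Z$ all four groups have rank at least $2^{\aleph_0}$. Equality holds because the algebras act on separable Hilbert spaces, and so have cardinality $2^{\aleph_0}$. ∎
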